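\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\fa}{\mathfrak a}
\newcommand{\e}{\varepsilon}
\newcommand{\be}{\bar\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\fid}{f_{\rm id}}
\newcommand{\hw}{\widehat w}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The free energy of the two dimensional dilute Bose gas\\ to second order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a two-dimensional Bose gas in the thermodynamic limit, with a repulsive interaction of finite range, possibly a hard core. We prove matching upper and lower bounds showing that, at low density, its free energy is given to second order by Bogoliubov--Popov theory. The bounds are uniform for temperatures up to any fixed multiple of the Berezinskii--Kosterlitz--Thouless temperature.
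\end{abstract}

\section{Introduction}

We study $N$ bosons in a square $\Lambda$ of side $L$, with Hamilton operator
\[
H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_{i<j}^N V(x_i-x_j)
\]
defined as a quadratic form on $L^2_s(\Lambda^N)$ with Dirichlet boundary conditions. The potential $V:\mathbb R^2\to[0,\infty]$ is measurable, radial, non-zero and supported in $|x|\le R_0$. Its scattering length $\fa>0$ is determined, for any $R>R_0$, by
\begin{equation}\label{eq:a}
\frac{4\pi}{\log(R/\fa)}=\inf\Big\{\int_{|x|<R}\big(2|\nabla\phi|^2+V|\phi|^2\big)dx:\ \phi=1\text{ on }|x|=R\Big\}.
\end{equation}
The free energy at density $\rho$ and temperature $T>0$ is
\[
f(\rho,T)=\lim_{L\to\infty,\ N/L^2\to\rho}-\frac T{L^2}\log\tr e^{-H_N/T}.
\]
The limit exists, is convex in $\rho$, and is the Legendre transform of the pressure \cite{Ru,Ro}. We write $\fid(\rho,T)$ for the free energy of the ideal gas. We are interested in the dilute limit $\rho\fa^2\to0$, and we set
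\[
Y=\frac1{|\log(\rho\fa^2)|},\qquad \delta=\frac1{|\log(\rho\fa^2Y)|},\qquad T_c=\frac{4\pi\rho}{|\log Y|},\qquad \rho_s=\rho\,\Big[1-\frac T{T_c}\Big]_+.
\]
Here $T_c$ is the predicted asymptotic value of the Berezinskii--Kosterlitz--Thouless temperature \cite{Po,FH}.

At $T=0$, the leading term $4\pi\rho^2Y$ of the energy was found in \cite{Sch} and proved in \cite{LY}. The expansion
\begin{equation}\label{eq:T0}
e(\rho)=4\pi\delta\rho^2\big(1+(2\gamma+\tfrac12+\log\pi)\delta+o(\delta)\big),
\end{equation}
with $\gamma$ Euler's constant, was established in \cite{FGJMO}. At positive temperature, it was shown in \cite{DMS,MS} that
\begin{equation}\label{eq:DMS}
f(\rho,T)=\fid(\rho,T)+4\pi Y(2\rho^2-\rho_s^2)(1+o(1)),
\end{equation}
where $o(1)$ is at most of order $\log|\log Y|/|\log Y|$. Recently, Haberberger and Junge \cite{HJ} obtained a second order upper bound for $f$. To our knowledge, no second order lower bound was known at positive temperature. In three dimensions, second order bounds at temperatures of the order of the chemical potential were proved in \cite{HHNST,HHST}.

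Our main theorem determines the second order in two dimensions, from above and from below.

\begin{theorem}\label{thm:main}
Let $V$ be as above and let $\theta\ge1$. Define
\begin{equation}\label{eq:fB}
\begin{split}
f_{\rm B}(\rho,T)=\;&\fid(\rho,T)+4\pi\delta\big[\rho^2+(\rho-\rho_s)^2\big]+4\pi\delta^2\rho^2\big(2\gamma+\tfrac12+\log\pi\big)\\
&+\frac T{(2\pi)^2}\int_{\mathbb R^2}\log\frac{1-e^{-\sqrt{k^4+16\pi\delta\rho_sk^2}/T}}{1-e^{-k^2/T}}\,dk.
\end{split}
\end{equation}
There exist $C,c>0$, depending only on $\theta$ and $R_0/\fa$, such that
\[
|f(\rho,T)-f_{\rm B}(\rho,T)|\le C\rho^2\,Y\,(Y+T/\rho)^{9/8}
\]
whenever $\rho\fa^2\le c$ and $0<T\le\theta T_c$.
\end{theorem}

It is useful to look at the two ends of the temperature range. If $T$ is of order $\rho Y$, the integral in (\ref{eq:fB}) is of order $\rho^2Y^2$ and the error is $O(\rho^2Y^{17/8})$. In this case the theorem identifies the thermal contribution of Bogoliubov's quasi-particles, and for $T\to0$ it recovers (\ref{eq:T0}). If instead $T/T_c\in(0,1)$ is fixed, it gives
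\[
f=\fid+4\pi Y(2\rho^2-\rho_s^2)+2Y\rho_sT\log\frac{eT}{16\pi\rho_s}+O\big(\rho^2Y|\log Y|^{-9/8}\big).
\]
This agrees with the equation of state predicted in \cite{Po,PS}, and it shows that the error rate in (\ref{eq:DMS}) is sharp. We make no statement on the existence of the phase transition. Its expected contribution, of order $YT^2$, is smaller than our error.

The proof starts from the key idea in the work of Caraci, Cenatiempo and Schlein \cite{CCS} on the Gross-Pitaevskii regime. They replace the singular interaction by a renormalized potential with integral of order $Y$ and range $Y^\alpha$. For large $\alpha$, the replacement tolerates errors that grow polynomially in $1/Y$. The price is a term proportional to $\alpha|\log Y|$, which cancels against the Bogoliubov sum. A related softening appears in the upper bound of \cite{FGJMO}. We perform this replacement for all eigenvalues of polynomial size, in boxes of polynomial size, and hence for the free energy in the thermodynamic limit.

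The remaining steps of \cite{CCS} rely on condensation, which is absent here \cite{Ho}. We use instead that the renormalized potential has a small coupling constant and a non-negative Fourier transform. Integrating in the coupling constant, we only need a lower bound on the structure factor. For non-zero Matsubara frequencies, we obtain it from the third moment sum rule of Puff \cite{Pu}; see \cite{St} for bounds of this type. For the zero frequency, we use Bogoliubov's inequality, in the form of \cite{DLS}. The heat kernel bounds on correlation functions go back to \cite{Gi,LS}. Our trial states are standard quasi-free states, as in \cite{NRS}.

In Sec.~\ref{sec:ren} we introduce the renormalized potential, and in Sec.~\ref{sec:up} we prove upper bounds. Sec.~\ref{sec:pair} states the main estimate on the pair density, from which we deduce the theorem in Sec.~\ref{sec:main}. This estimate is proved in Sec.~\ref{sec:S}. App.~\ref{app:A} justifies the renormalization, and App.~\ref{app:B} contains some explicit computations.

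\section{Renormalization of the Interaction}\label{sec:ren}

By scaling, we take $\rho=1$ from now on, and we abbreviate $\fid=\fid(1,T)$. We set
\[
\e=Y+T,\qquad \be=\e|\log\e|,\qquad \rho_n=1-\rho_s=\min\{1,T|\log Y|/4\pi\}.
\]
We always assume $Y$ to be small. Then $\e$ is small, $Y|\log Y|\le\be$ and $T|\log Y|\le C$.

For a square $Q$ of side $r$, let $t_Q=r^{-4}\,1_Q*1_{-Q}$. Let $u$ be the average of $t_Q$ over all orientations of $Q$, and over $r$ with a smooth probability density supported in $(1/4,1/2)$. Then $u\ge0$ is radial, non-increasing, Lipschitz and supported in the unit disc, with $\int u=1$. Moving one radial derivative onto the smooth density, we find $|\nabla^2u(x)|\le C/|x|$. Moreover,
\[
0\le\widehat u(k)\le\min\{1,C/k^2\},\qquad 1-\widehat u(k)\le Ck^2.
\]
We write $u_r=r^{-2}u(\cdot/r)$ and, for $\alpha\ge10$, we define
\[
\ell=Y^\alpha,\qquad w=u_\ell,\qquad \log\ell_w=\iint w(x)w(y)\log|x-y|\,dxdy=\log\ell+O(1).
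\]

\begin{lemma}\label{lm:g}
There exists $g>0$ such that $gw$ has scattering length $\fa$. It satisfies
\begin{equation}\label{eq:g}
g=8\pi\delta\big(1-\delta\log(\ell_w^2Y)\big)+O(Y^3\log^2Y).
\end{equation}
\end{lemma}

The proof is in App.~\ref{app:B}. Let $H_\la$ be the Hamiltonian with pair potential $\la w$ on the bosonic Fock space over the torus of side $L$, and let $\cN$ be the number of particles operator. For a state $\Gamma$ we set
\[
\cF_\la(\Gamma)=L^{-2}\big(\tr H_\la\Gamma+T\tr\Gamma\log\Gamma\big),\qquad f_L(\la)=\min\{\cF_\la(\Gamma):\tr\cN\Gamma=L^2\}.
\]

\begin{prop}\label{prop:ren}
If $\alpha$ is a sufficiently large absolute constant, then
\[
\big|f(1,T)-\lim_{L\to\infty}f_L(g)\big|\le CY^4.
\]
\end{prop}

The proposition is proved in App.~\ref{app:A}. We fix such an $\alpha$.

In Sec.~\ref{sec:up}--\ref{sec:S}, all estimates hold up to errors that vanish as $L\to\infty$, with the other parameters fixed. We write $\int_k$ for $L^{-2}\sum_{k\in(2\pi/L)\mathbb Z^2}$, and we use the same normalization when the range of $k$ is restricted. For explicit functions, we identify this sum with $(2\pi)^{-2}\int dk$.

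\section{The Bogoliubov Free Energy}\label{sec:up}

For $\nu>0$ let $E_k=(k^4+2\nu\hw(k)k^2)^{1/2}$, and define
\[
\Phi(\nu)=\int_k\Big[\frac{E_k-k^2-\nu\hw(k)}2+T\log\frac{1-e^{-E_k/T}}{1-e^{-k^2/T}}\Big],\qquad F(\la)=\frac\la2(1+\rho_n^2)+\Phi(\la\rho_s).
\]
We denote by $I(\nu)$ the integral of the second term in $\Phi$, with $\hw$ replaced by one. We also set
\[
\sigma_r(\nu)=\frac12\int_k\widehat u_r(k)\Big(\frac{k^2}{E_k}\coth\frac{E_k}{2T}-1\Big),\qquad D(m)=\frac T{4\pi}\log_+\frac Tm.
\]
Then $\Phi'(\nu)=\sigma_\ell(\nu)$, which we abbreviate by $\sigma$. Notice that
\begin{equation}\label{eq:D}
D(m)=T/T_c+O(\be)\qquad\text{if }|\log(m/Y)|\le C|\log\e|.
\end{equation}

\begin{lemma}\label{lm:int}
For all $\nu>0$, we have
\begin{equation}\label{eq:I}
I'(\nu)=D(2\nu)+O\big(\min\{T,\nu\log(2+T/\nu)\}\big).
\end{equation}
For $Y^4\le\nu\le1$ and $\ell\le r\le1$, we have
\begin{align}
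\sigma_r(\nu)&=D(2\nu)+O(\nu|\log Y|+r^2),\label{eq:sigma}\\
\Phi(\nu)&=\frac{\nu^2}{16\pi}\Big(\frac12+2\gamma+\log\frac{\nu\ell_w^2}8\Big)+I(\nu)+O(\ell).\label{eq:Phi}
\end{align}
\end{lemma}

The proof is deferred to App.~\ref{app:B}. The next proposition collects the upper bounds we need.

\begin{prop}\label{prop:up}
Let $\e^2g\le\la\le g$. Then
\begin{equation}\label{eq:up1}
f_L(\la)\le\fid+\frac\la2(2-\rho_s^2)+C\la(\rho_s+\e)\be.
\end{equation}
If $\rho_s\ge\e^{2/15}$, there is a state $\Gamma$ with density $1-\e^{1/2}$ such that
\begin{equation}\label{eq:up2}
\cF_\la(\Gamma)\le\fid+\frac\la2(2-\rho_s^2)-\la\e^{1/2}(2-\rho_s)+C\la\be,
\end{equation}
and furthermore
\begin{equation}\label{eq:up3}
f_L(g)\le\fid+F(g)+Cg\be^2.
\end{equation}
\end{prop}

\begin{proof}
Take a translation invariant quasi-free state with $\av{a_k^*a_k}=n_k$ and real $\av{a_ka_{-k}}=m_k$, and displace the field by the constant $\sqrt y$. Set $x=\int_kn_k$. By Wick's theorem and $0\le\hw\le1$, the interaction energy per unit area is at most
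\begin{equation}\label{eq:wick}
\frac\la2\Big[(x+y)^2+2y\int_k\hw\,(n_k+m_k)+x^2+\Big(\int_k|m_k|\Big)^2\Big].
\end{equation}
We first use the ideal Gibbs state with density $x=\min\{1,T|\log\la|/4\pi\}=\rho_n+O(\be)$. The ideal gas at density $x$ has chemical potential $T\log(1-e^{-4\pi x/T})$, so $\fid(x,T)\le\fid+C\la T^2$. Also, (\ref{eq:wick}) is at most $\frac\la2[2(x+y)^2-y^2]$. The choices $y=1-x$ and $y=1-x-\e^{1/2}$ give (\ref{eq:up1}) and (\ref{eq:up2}).

For (\ref{eq:up3}), let $\nu=g\rho_s$. We leave the modes $k^2\le\e^2\nu$ empty. On the others we take the Gibbs state of the quadratic Hamiltonian with diagonal coefficient $k^2+\nu\hw$ and off-diagonal coefficient $\nu\hw$, so that
\[
n_k=\frac{k^2+\nu\hw}{2E_k}\coth\frac{E_k}{2T}-\frac12,\qquad m_k=-\frac{\nu\hw}{2E_k}\coth\frac{E_k}{2T}.
\]
With $\coth s\le1+1/s$ we find $\int_k|m_k|\le C\be$. By (\ref{eq:D}) and (\ref{eq:sigma}),
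\[
\sigma':=\int_k\hw(n_k+m_k)=\sigma+O(\e^3)=\rho_n+O(\be).
\]
Since $\int_k(1-\hw)n_k\le C\ell^2$, we have $x=\sigma'+O(\be)<1$, and we can choose $y=1-x$. The omitted modes contribute $O(\e^2\nu)$ to the free energy of the quadratic Hamiltonian, because $T|\log Y|\le C$. Since $T\int_k\log(1-e^{-k^2/T})\le\fid$, the kinetic and entropy terms add up to at most $\fid+\Phi(\nu)-\nu\sigma'+C\e^2\nu$. With (\ref{eq:wick}),
\[
f_L(g)\le\fid+\Phi(\nu)+\frac g2\big[1+2\rho_n\sigma'-\sigma'^2+(x-\sigma')^2\big]+Cg\be^2.
\]
The claim follows from $2\rho_n\sigma'-\sigma'^2\le\rho_n^2$.
\end{proof}

\section{The Pair Density}\label{sec:pair}

Let $\e^2g\le\la\le g$. The minimizer for $f_L(\la)$ is the Gibbs state of $\cH=H_\la-\mu\cN$, with $\mu$ chosen so that the density is one. We denote expectations in this state by $\av\cdot$, and we define
\[
\rho_2(x-y)=\av{a_x^*a_y^*a_ya_x},\qquad W=W(\la)=\int w\rho_2,\qquad \cE=f_L(\la)-\frac\la2W-\fid.
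\]
The function $f_L$ is concave, with $f_L'(\la)=W/2$ almost everywhere. The Gibbs variational principle for the ideal gas gives $\cE\ge0$. By (\ref{eq:up1}),
\begin{equation}\label{eq:EW}
\frac{2\cE}\la+W\le2-\rho_s^2+C\be.
\end{equation}
The following lower bound on $W$ is the core of the proof.

\begin{prop}\label{prop:W}
Let $\e^2g\le\la\le g$. Then
\[
W(\la)\ge\begin{cases}2F'(\la)-C\e^{9/8}&\text{if }\rho_s\ge\e^{2/15},\\ 2-\rho_s^2-C\e^{9/8}&\text{if }\rho_s<\e^{2/15}.\end{cases}
\]
\end{prop}

We prove it in Sec.~\ref{sec:S}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

By Prop.~\ref{prop:ren}, it is enough to estimate $f_L(g)$. Assume first that $\rho_s\ge\e^{2/15}$, and set $\la_0=\e^2g$. We have $f_L(\la_0)\ge\fid$ and, by Lemma~\ref{lm:int}, $F(\la_0)\le C\la_0$. Since $W\ge0$, Fatou's lemma allows us to integrate Prop.~\ref{prop:W} in the limit $L\to\infty$. We obtain
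\[
f_L(g)\ge\fid+\frac12\int_{\la_0}^gW(\la)\,d\la\ge\fid+F(g)-CY\e^{9/8}.
\]
The matching upper bound is (\ref{eq:up3}).

It remains to evaluate $F(g)$ with (\ref{eq:Phi}). In the first term of (\ref{eq:Phi}) we replace $\nu=g\rho_s$ by $g$. In $I(g\rho_s)$ and in $g\rho_n^2$ we replace $g$ by $8\pi\delta$. By (\ref{eq:g}), (\ref{eq:I}) and $\rho_n\le T|\log Y|$, these changes cost $O(TY^2\log^2Y)$. Finally, (\ref{eq:g}) shows that $\ell_w$ cancels:
\[
\frac g2+\frac{g^2}{16\pi}\Big(\frac12+2\gamma+\log\frac{g\ell_w^2}8\Big)=4\pi\delta+4\pi\delta^2\Big(2\gamma+\frac12+\log\pi\Big)+O(Y^3\log^2Y).
\]
Hence $\fid+F(g)=f_{\rm B}+O(Y\e^{3/2})$, which proves the theorem in this case.

If $\rho_s<\e^{2/15}$, then (\ref{eq:up1}), $\cE\ge0$ and Prop.~\ref{prop:W} give
\[
f_L(g)=\fid+\frac g2(2-\rho_s^2)+O(Y\e^{9/8}).
\]
Here $\e\ge c/|\log Y|$, so terms of order $Y^2|\log Y|$ are negligible. Integrating (\ref{eq:I}), we find $I(8\pi\delta\rho_s)=8\pi\delta\rho_s\rho_n+O(Y\e^{2/15}\be)$. Since $1+\rho_n^2+2\rho_s\rho_n=2-\rho_s^2$, the theorem follows. \qed

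\section{Analysis of the Structure Factor}\label{sec:S}

In this section we prove Prop.~\ref{prop:W}. We write $e^{ikx}$ for $e^{ik\cdot x}$ and $p=-i\nabla$. Let $\rho_k=d\Gamma(e^{ikx})$ for $k\ne0$, let $\rho_0=\cN-L^2$, and let $S(k)=L^{-2}\av{\rho_k^*\rho_k}$. Then
\begin{equation}\label{eq:WS}
\int u_r\rho_2=1+\int_k\widehat u_r(k)(S(k)-1).
\end{equation}
The momentum distribution $dn=L^{-2}\sum_p\av{a_p^*a_p}\delta_p$ is an even probability measure. With $M=\sup\rho_2$, Cauchy-Schwarz gives, for functions or finite measures $h_i$,
\begin{equation}\label{eq:mom}
|\av{a^*(h_1)a(h_2)}|\le\|h_1\|_1\|h_2\|_1,\qquad |\av{a^*(h_1)a^*(h_2)a(h_3)a(h_4)}|\le M\prod_i\|h_i\|_1.
\end{equation}
Since $w$ is bounded and $\hw\ge0$, all moments of $\cN$ and of the kinetic energy are finite at fixed $L$. In particular, the spectral sums below converge.

\subsection{Sum rules}

Choose an eigenbasis of $\cH$ with eigenvalues $\xi_i$ and Gibbs weights $P_i$. For an operator $A$ and $\omega_l=2\pi lT$, $l\in\mathbb Z$, define
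\[
\chi_l(A)=L^{-2}\sum_{i,j}|A_{ji}|^2\,\frac{(P_i-P_j)(\xi_j-\xi_i)}{(\xi_j-\xi_i)^2+\omega_l^2}\ge0.
\]
If $l=0$ and $\xi_i=\xi_j$, the fraction is read as $P_i/T$. The identity $T\sum_l\frac{2s}{s^2+\omega_l^2}=\coth\frac s{2T}$ gives
\begin{equation}\label{eq:mats}
T\sum_l\chi_l(A)=\frac1{2L^2}\av{A^*A+AA^*}.
\end{equation}
We write $\chi_l(k)=\chi_l(\rho_k)$, so that $S(k)=T\sum_l\chi_l(k)$. We also set $\Delta_k(p)=k^2+2k\cdot p$.

Let $\Gamma_2$ be the two-particle density matrix, normalized to have diagonal $\rho_2$. For two-particle operators we define a non-negative form and its seminorm by
\[
(A,B)_w=L^{-2}\tr\big(A^*w(x_1-x_2)B\,\Gamma_2\big),\qquad \|A\|_w^2=(A,A)_w.
\]

\begin{lemma}\label{lm:sum}
i) For $k\ne0$ and $l\in\mathbb Z$, we have $\chi_l(k)\ge2k^2/(\omega_l^2+\Omega_k^2)$, where
\begin{equation}\label{eq:Omega}
\Omega_k^2=k^4+12\int(k\cdot p)^2dn+\frac{2\la}{k^2}\int\rho_2(x)(1-\cos k\cdot x)(k\cdot\nabla)^2w(x)\,dx.
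\end{equation}
Moreover, $k^2/\Omega_k\le S(k)\le T\chi_0(k)+k^2/T$.

ii) Let $z(p),j(p)$ be real and bounded, one of them even and the other odd under $p\mapsto-p-k$. Set $\mathbf j=e^{ikx_1}j(p_1)+e^{ikx_2}j(p_2)$. Then
\begin{equation}\label{eq:bog}
\chi_0\big(d\Gamma(e^{ikx}z(p))\big)\ge2\int(2zj-\Delta_kj^2)\,dn-\cD_k(j),
\end{equation}
where
\[
\cD_k(j)=\frac\la2\Big[\|\mathbf j\|_w^2+\|\mathbf j^*\|_w^2-\operatorname{Re}(\mathbf j^*\mathbf j+\mathbf j\mathbf j^*,1)_w\Big].
\]
If $j$ is the Fourier transform of a measure with total variation $v$, then $|\cD_k(j)|\le C\la Mv^2$.
\end{lemma}

\begin{proof}
We start with ii). Let $A=d\Gamma(e^{ikx}z)$ and $J=d\Gamma(e^{ikx}j)$. Cauchy-Schwarz in the spectral sums gives Bogoliubov's inequality
\[
L^2\chi_0(A)\ge2\operatorname{Re}\av{[A^*,J]}-\av{[J^*,[\cH,J]]}.
\]
We have $[A^*,J]=d\Gamma\big((zj)(p)-(zj)(p-k)\big)$. By parity, its expectation is $2L^2\int zj\,dn$. In the same way, the kinetic energy contributes $2L^2\int\Delta_kj^2dn$ to the double commutator. The interaction contributes $\frac\la2\tr[\mathbf j^*,[w,\mathbf j]]\Gamma_2=L^2\cD_k(j)$. The last claim holds because a translation followed by a phase has seminorm at most $M^{1/2}$.

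For i), consider the positive measure with weights $L^{-2}|(\rho_k)_{ji}|^2(P_i-P_j)(\xi_j-\xi_i)$ at the points $(\xi_j-\xi_i)^2$. Let $J=[\cH,\rho_k]=d\Gamma(e^{ikx}\Delta_k)$. The mass of the measure is $L^{-2}\av{[\rho_k^*,J]}=2k^2$, and its first moment is $L^{-2}\av{[J^*,[\cH,J]]}$. The kinetic part of this moment is
\[
2\int\Delta_k^3\,dn=2k^6+24k^2\int(k\cdot p)^2dn.
\]
Since $J$ is a first order differential operator, the potential part is $L^{-2}$ times the expectation of
\[
8\la\sum_{i<j}\big(1-\cos k\cdot(x_i-x_j)\big)(k\cdot\nabla)^2w(x_i-x_j).
\]
So the first moment equals $2k^2\Omega_k^2$, and Jensen's inequality gives the bound on $\chi_l(k)$. Summing over $l$ gives the lower bound on $S$. The upper bound follows from $\chi_l(k)\le2k^2/\omega_l^2$ for $l\ne0$.
\end{proof}

\subsection{A priori bounds}

Let $m_0=-T\log(1-e^{-4\pi/T})$, so that $-m_0$ is the chemical potential of the ideal gas.

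\begin{lemma}\label{lm:n}
We have $\int p^2dn\le C(T^2+\cE)$ and $\int_{|p|>1}p^2dn\le C(e^{-1/(4T)}+\cE)$. For $m\ge m_0$, the following identities hold up to errors $O(T+\cE/m)$:
\[
\int\min\Big\{\frac{p^2}m,\Big(\frac m{p^2}\Big)^{1/4}\Big\}dn=0,\quad \int(1-e^{-p^2/m})\,dn=D(m),\quad \int\log_+\frac{p^2}m\,dn=\frac{2\pi}TD(m)^2.
\]
\end{lemma}

\begin{proof}
Let $|h(p)|\le p^2/m$. We apply the Gibbs variational principle with the one-particle energies $p^2+m_0\pm mh/2$, and we expand the ideal pressure to second order in $h$. This gives
\begin{equation}\label{eq:ent}
\Big|\int h\,dn-\int_p\frac{h(p)}{e^{(p^2+m_0)/T}-1}\Big|\le\frac{2\cE}m+CmT\int_p\frac{h(p)^2}{p^4}e^{-p^2/(4T)}.
\end{equation}
The first two bounds follow with $m=1$. The other three integrands are bounded by $C\min\{p^2/m,(p^2/m)^{1/4}\}$. For them the last term in (\ref{eq:ent}) is $O(T)$, and so is the effect of replacing $m_0\le m$ by zero. The resulting integrals are evaluated with
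\begin{equation}\label{eq:zero}
\int_0^\infty\Big(\frac1{e^s-1}-\frac{1_{s<1}}s\Big)ds=0.\qedhere
\end{equation}
\end{proof}

Next we control $\rho_2$. Positivity of the double commutator gives
\begin{equation}\label{eq:dc}
0\le\av{[a_p,[\cH,a_p^*]]}\le p^2-\mu+2\la,
\end{equation}
and hence $\mu\le2\la$. Let $h_x^t$ be the heat kernel at time $t$, centered at $x$. Since $w\ge0$, the Feynman-Kac formula allows us to drop all interactions of two given particles. Thus
\begin{equation}\label{eq:FK}
a_xa_ye^{-t\cH}\preceq e^{4\la t}e^{-t\cH}a(h_x^t)a(h_y^t),
\end{equation}
where $\preceq$ is the pointwise order between non-negative integral kernels. We will also use that
\begin{equation}\label{eq:var}
\operatorname{Var}d\Gamma(h_x^t)=\int_ke^{-2tk^2}S(k)\le M+C/t.
\end{equation}

\begin{lemma}\label{lm:M}
We have $M\le1+C(\rho_n+\e^{1/2})$ and
\begin{equation}\label{eq:Om2}
\Omega_k^2\le k^4+2\la\hw(k)k^2+Cbk^2,\qquad b=T^2+\cE+\la(\rho_n+\e^{1/2}).
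\end{equation}
\end{lemma}

\begin{proof}
Let $t=\e^{-1/2}\le1/(2T)$ and $A=a(h_x^t)a(h_y^t)$. By (\ref{eq:FK}), its adjoint, and H\"older's inequality for traces,
\[
\rho_2(x-y)\le e^{8\la t}\,\frac{\tr\big(e^{-2t\cH}Ae^{-(1/T-2t)\cH}A^*\big)}{\tr e^{-\cH/T}}\le e^{8\la t}\max\{\av{A^*A},\av{AA^*}\}.
\]
In particular, $M<\infty$. Normal ordering gives $\av{AA^*}\le\av{A^*A}+C/t$, and Jensen's inequality gives $\av{A^*A}\le\av{d\Gamma(h_x^t)d\Gamma(h_y^t)}$. Therefore
\begin{equation}\label{eq:M1}
M\le(1+C\e^{1/2})\Big(1+\int_ke^{-2tk^2}S(k)\Big).
\end{equation}

We have $\cE\le C\la$ by (\ref{eq:EW}), and $\int x^2|\nabla^2w|\le C$. So Lemma~\ref{lm:n} implies $\Omega_k^2\le k^4+b_0k^2$ with $b_0=C(T^2+Y+YM)$. By Lemma~\ref{lm:sum}, the negative part of $S-1$ is at most $\min\{1,b_0/k^2\}$. Hence, for $r\ge\ell$,
\begin{equation}\label{eq:neg}
\int_k\widehat u_r\,(S-1)_-\le Cb_0|\log Y|\le C\be(1+M).
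\end{equation}
With (\ref{eq:WS}) and (\ref{eq:EW}), this yields $\int_k\hw(S-1)_+\le2\rho_n+C\be(1+M)$. We insert this bound in (\ref{eq:M1}) on the set where $\hw\ge1/2$. On its complement we use $e^{-2tk^2}\le\e e^{-tk^2}$ and (\ref{eq:var}). We obtain
\[
M\le1+C(\rho_n+\e^{1/2})+C\be M,
\]
which proves the first claim.

By (\ref{eq:WS}) and (\ref{eq:neg}), we now have $\int u_r\rho_2\ge1-C\be$. With the upper bound on $\rho_2$, it follows that $\int u_r|\rho_2-1|\le C(\rho_n+\e^{1/2})$. For $r$ a large multiple of $\ell$, we have $x^2|\nabla^2w|\le Cu_r$. We can thus replace $\rho_2$ by one in (\ref{eq:Omega}), with an error $Cbk^2$. This gives (\ref{eq:Om2}).
\end{proof}

\subsection{Contributions from short distances}

We distinguish three regimes:
\begin{itemize}
\item[(I)] $|\log Y|\le\e^{-1/4}$. Then $\rho_n\le\e^{3/4}$.
\item[(II)] $|\log Y|>\e^{-1/4}$ and $\rho_s\ge\e^{2/15}$.
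\item[(III)] $|\log Y|>\e^{-1/4}$ and $\rho_s<\e^{2/15}$.
\end{itemize}
In (II) and (III), $Y$ and $m_0$ are smaller than any power of $\e$, while $T\ge\e/2$ and $|\log Y|\le C/\e$. In these two regimes a loss of $|\log Y|$ is too large, and we first increase the range of the test potential. We choose $\ell_1\in[\e^2,2\e^2)$ such that $\ell_1/\ell$ is a power of two. In (I) we take $\ell_1=\ell$. We write $w_1=u_{\ell_1}$.

\begin{lemma}\label{lm:short}
We have $W\ge\int w_1\rho_2-C\e^2$.
\end{lemma}

\begin{proof}
Only (II) and (III) need to be considered. Divide a square $Q$ of side $2r$ into four squares $Q_1,\dots,Q_4$ of side $r$, and let $N_Q$ be the number of particles in $Q$. Set $\zeta(x,y)=4\sum_i1_{Q_i}(x)1_{Q_i}(y)-1_Q(x)1_Q(y)$. Then
\[
\int(t_{Q_1}-t_Q)\rho_2=\frac{\av\Sigma}{16r^4},\qquad \Sigma=\sum_{i\ne j}\zeta(x_i,x_j)\ge-3N_Q.
\]
Let $m\ge2$. Since $\av{N_Q(N_Q-1)}\le Cr^4$, the configurations with $N_Q>m$ contribute at least $-Cr^4/m$ to $\av\Sigma$.

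The condition $N_Q\le m$ is unchanged when one particle moves inside $Q$, and $\zeta(\cdot,y)$ has mean zero. By the $L^1$ Poincar\'e inequality, $|\int_Q\zeta(x_i,x_j)|\psi|^2dx_i|\le Cr\int_Q|\psi||\nabla_i\psi|dx_i$ for any wave function $\psi$. With Cauchy-Schwarz,
\[
|\av{1_{N_Q\le m}\Sigma}|\le Cr\av{N_Q(N_Q-1)}^{1/2}\Big(\int_Q\av{\nabla a_x^*\min\{m,N_Q\}\nabla a_x}dx\Big)^{1/2}.
\]
We split $a_x$ with a smooth, compactly supported momentum cutoff equal to one for $|p|\le1$. For the high momenta we bound the minimum by $m$. For the low momenta we bound it by $N_Q$ and use (\ref{eq:mom}). The last integral is thus at most $C(mr^2K+r^4)$, with $K=\int_{|p|>1}p^2dn$. Hence
\[
\int(t_{Q_1}-t_Q)\rho_2\ge-C\big(m^{-1}+(mK)^{1/2}+r\big).
\]
By Lemma~\ref{lm:n}, $K$ is smaller than any power of $\e$. We take $m=\e^{-3}$, average over $Q$ as in the definition of $u$, and sum over the at most $C/\e$ dyadic scales between $\ell$ and $\ell_1$.
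\end{proof}

\subsection{Contributions from high frequencies and high momenta}

Let $\nu=\la\rho_s$ in (I) and (II), and $\nu=\la$ in (III). We define
\[
k_1^2=\max\{\la\e^{-3},m_0\},\qquad D_1=D(k_1^2),\qquad B=\int_{|k|\le k_1}\frac T{k^2+2\nu}=\frac T{4\pi}\log\Big(1+\frac{k_1^2}{2\nu}\Big).
\]
By (\ref{eq:D}) and $D(m_0)=1+O(T)$, we have $D_1=\rho_n+O(\be)$. Also, $\hw_1(k)\ge1-C\e^2$ for $|k|\le k_1$. In (I) and (II), we have $m_0\le2TYe^{-4\pi\rho_s/T}\le\e\la$. With (\ref{eq:sigma}), it follows that
\begin{equation}\label{eq:B}
\begin{aligned}
&B\le C\be,\quad \sigma=\rho_n+O(\be)&&\text{in (I) and (II)},\\
&B=\sigma-D_1+O(\e^2)&&\text{in (II) and (III)}.
\end{aligned}
\end{equation}

\begin{prop}\label{prop:high}
We have
\begin{equation}\label{eq:high}
W\ge1+2\sigma-2B-D_1^2+T\int_{|k|\le k_1}\hw_1\chi_0(k)-C\e^{1/2}\be-C|\log Y|\,\cE.
\end{equation}
\end{prop}

\begin{proof}
Let $\chi_l^{\rm B}(k)=2k^2/(\omega_l^2+E_k^2)$. Then $\int_k\hw_1(T\sum_l\chi_l^{\rm B}-1)=2\sigma_{\ell_1}(\nu)=2\sigma+O(\e^2)$. By Lemma~\ref{lm:short} and (\ref{eq:WS}),
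\begin{equation}\label{eq:comp}
W\ge1+2\sigma+T\sum_l\int_k\hw_1(\chi_l-\chi_l^{\rm B})-C\e^2.
\end{equation}

We start with $l\ne0$. Since $\la-\nu\le b$, Lemmas~\ref{lm:sum} and \ref{lm:M} give
\[
T\sum_{l\ne0}(\chi_l^{\rm B}-\chi_l)\le T\sum_{l\ne0}\frac{Cbk^4}{(\omega_l^2+E_k^2)^2}\le\frac{Cbk^4}{(E_k+T)^3}\le\frac{Cb}{k^2+\nu+T}.
\]
The integral against $\hw_1$ is at most $Cb|\log Y|$ in (I), and at most $Cb|\log\e|$ otherwise. In both cases it is covered by the errors in (\ref{eq:high}).

For $l=0$ and $|k|\le k_1$, we keep $\chi_0$ and use $T\int_{|k|\le k_1}\hw_1\chi_0^{\rm B}\le2B+C\e^2$.

For $l=0$ and $|k|>k_1$, fix a smooth odd function $\varphi$ with $\varphi(s)=1/s$ for $|s|\ge1$. Since $\varphi\in H^1(\mathbb R)$, its Fourier transform is integrable. We set $\varphi_\e=\e^{-1}\varphi(\cdot/\e)$ and apply (\ref{eq:bog}) with $z=1$ and $j=k^{-2}\varphi_\e(\Delta_k/k^2)$. We obtain
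\[
\chi_0(k)\ge\frac2{k^2}\int q\Big(1+\frac{2k\cdot p}{k^2}\Big)dn-\frac{C\la}{\e^2k^4},\qquad q(s)=2\varphi_\e(s)-s\varphi_\e(s)^2.
\]
The function $q$ is odd, bounded by $C/\e$, and equal to $1/s$ for $|s|\ge\e$. Since $\chi_0^{\rm B}\le2/k^2$,
\begin{equation}\label{eq:G0}
T\int_{|k|>k_1}\hw_1(\chi_0-\chi_0^{\rm B})\ge2T\int G\,dn-C\e^2,\qquad G(p)=\int_{|k|>k_1}\frac{\hw_1(k)}{k^2}\Big[q\Big(1+\frac{2k\cdot p}{k^2}\Big)-1\Big].
\end{equation}
The Riemann sums defining $G$ are bounded and converge locally uniformly in $p$. As $\int p^2dn\le C$, we may replace them by integrals.

To compute $G$, take $p$ along the first axis, substitute $y=2|p|k/k^2$ and set $R=2|p|/k_1$. With $\tilde q(s)=\frac12[q(1+s)+q(1-s)]$, and viewing $\hw_1$ as a function of the radius,
\[
G(p)=\frac1{4\pi^2}\int_{|y|<R}\hw_1(2|p|/|y|)\,\big(\tilde q(y_1)-1\big)\frac{dy}{y^2}.
\]
On an annulus $r<|y|<2r$, the integral of $|\tilde q-1|/y^2$ is at most $C|\log\e|\min\{r^2,1\}$. For $r\ge1$, the integral of $|\tilde q|/y^2$ is at most $C|\log\e|r^{-1/2}$. In particular, using $1-\hw_1(k)\le C\ell_1|k|$, we can replace $\hw_1$ by one at the cost $C\ell_1|p||\log\e|$. Furthermore, as $\eta\to0$,
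\begin{align*}
\int_{|y_1|>\eta}\tilde q(y_1)\frac{dy}{y^2}&=2\pi\ {\rm p.v.}\!\int_\eta^\infty\frac{ds}{s(1-s^2)}+O(\e)=-2\pi\log\eta+O(\e)+o(1),\\
\int_{|y_1|>\eta,\ |y|<R}\frac{dy}{y^2}&=2\pi\log\frac R{2\eta}+o(1).
\end{align*}
In the first line we integrated over $y_2$ and used that $q(s)-1/s$ is odd and supported in $[-\e,\e]$. We use these formulas for $R\ge2$, and the first annulus bound for $R<2$. The result is
\[
G(p)=-\frac1{4\pi}\log_+\frac{p^2}{k_1^2}+O\Big(\e+|\log\e|\big(\ell_1|p|+\min\{R^2,R^{-1/2}\}\big)\Big).
\]
Since $\cE/k_1^2\le C\e^3$, Lemma~\ref{lm:n} gives $2T\int G\,dn=-D_1^2+O(\e\be)$. Inserting this into (\ref{eq:G0}) and (\ref{eq:comp}), we obtain (\ref{eq:high}).
\end{proof}

Prop.~\ref{prop:high} improves the a priori bounds. In (I) and (II), (\ref{eq:B}) and $\cE\le C\la$ imply
\[
W\ge2-\rho_s^2+T\int_{|k|\le k_1}\hw_1\chi_0(k)-C\be.
\]
Comparing with (\ref{eq:EW}), we find
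\begin{equation}\label{eq:impr}
\cE\le C\la\be,\qquad T\int_{|k|\le k_1}\chi_0(k)\le C\be.
\end{equation}
We also have $f_L(\la)\ge\fid+\frac\la2(2-\rho_s^2)-C\la\be$. The Gibbs state minimizes $\cF_\la(\Gamma)-\mu L^{-2}\tr\cN\Gamma$, so a comparison with the state in (\ref{eq:up2}) yields
\begin{equation}\label{eq:mu}
\mu\ge\la\big(2-\rho_s-C\e^{1/2}|\log\e|\big).
\end{equation}

\subsection{Contributions from low momenta}

In this subsection we assume (I) or (II). We set
\[
k_0^2=\e^{2/3}\la,\qquad \tau=\e^{1/3}|\log\e|,\qquad \Pi(p)=e^{-p^2/k_0^2},\qquad \Pi^{(k)}(p)=\Pi(p+k).
\]
We write $\Pi_i=\Pi(p_i)$ and $\phi_x=a(h_x^{1/k_0^2})$. By Lemma~\ref{lm:n}, (\ref{eq:D}) and (\ref{eq:impr}),
\begin{equation}\label{eq:Pi}
\int\Pi\,dn=\rho_s+O(\tau),\qquad \av{\phi_0^*\phi_0}=\int\Pi^2dn=\rho_s+O(\tau).
\end{equation}
Terms containing $\Pi^{(k)}$ are small on average over $k$. We denote by $e_k$ any non-negative quantity with $\int_ke_k^2\le Ck_0^2$. For example, Jensen's inequality gives
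\begin{equation}\label{eq:ek}
\int\Pi^{(k)}dn\le e_k,\qquad \int|\Delta_k|\,\Pi^{(k)}dn\le(k^2+k_0^2)e_k.
\end{equation}

\begin{lemma}\label{lm:four}
We have
\[
\|\Pi_1\|_w^2\le\rho_s+C\tau,\qquad (\Pi_1\Pi_2,1)_w\le\rho_s^2+C\tau,\qquad (\Pi_1^2,1)_w\ge\rho_s(2-\rho_s)-C\tau.
\]
\end{lemma}

\begin{proof}
We start with the third bound. From $s\ge T(1-e^{-s/T})$ and the spectral representation, $\av{[a_p,\cH]a_p^*}\ge T\av{[a_p,a_p^*]}\ge0$. With (\ref{eq:dc}) and $\mu\ge0$, this gives $\av{a_p^*[a_p,\cH]}\ge-p^2-2\la$. We multiply by $\Pi(p)^2$ and sum over $p$:
\[
\int(p^2-\mu)\Pi^2dn+\la(\Pi_1^2,1)_w\ge-Ck_0^2.
\]
The third bound follows from $p^2\Pi^2\le k_0^2$, (\ref{eq:mu}) and (\ref{eq:Pi}).

In (I), the first two bounds follow from (\ref{eq:mom}) and Lemma~\ref{lm:M}, because $\rho_n\le\e^{3/4}$. From now on we assume (II).

For the first bound, it is enough to show that
\begin{equation}\label{eq:first}
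\av{\phi_0^*a_y^*a_y\phi_0}\le\rho_s+C\tau\qquad\text{for all }y.
\end{equation}
By translation invariance and (\ref{eq:mom}), the left hand side is Lipschitz in $y$ with constant $Ck_0$. We can therefore replace $a_y^*a_y$ by $d\Gamma(h)$, with $h=h_y^{1/\la}$, at the cost $C\e^{1/3}$. Commuting $d\Gamma(h)$ to the left costs $C\la$. Cauchy-Schwarz then gives
\[
\av{\phi_0^*a_y^*a_y\phi_0}\le\av{\phi_0^*\phi_0}+C\big(\operatorname{Var}d\Gamma(h)\big)^{1/2}+C\tau.
\]
By (\ref{eq:var}), the upper bound on $S$ in Lemma~\ref{lm:sum}, and (\ref{eq:impr}),
\[
\operatorname{Var}d\Gamma(h)\le\int_{|k|\le k_1}S(k)+Ce^{-k_1^2/\la}\le C\be+Ck_1^4/T\le C\be.
\]
This proves (\ref{eq:first}).

For the second bound, let $\psi_x=a(h_x^{1/T})$ and $X=\phi_0^*\psi_0$. For $|y|\le\ell$, (\ref{eq:FK}) with $t=1/T$ and cyclicity of the trace give
\[
\av{\phi_0^*\phi_y^*a_ya_0}\le e^{4\la/T}\av{\psi_0\psi_y\phi_0^*\phi_y^*}\le\av{X^2}+C\e.
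\]
In the last step we normal ordered and used (\ref{eq:mom}). Set $Z=X^*-X$. Normal ordering again, and using Jensen's inequality and (\ref{eq:first}), we find
\begin{equation}\label{eq:XZ}
2\av{X^2}+\av{Z^*Z}=\av{X^*X+XX^*}\le2\av{\phi_0^*\psi_0^*\psi_0\phi_0}+CT\le2\rho_s+C\tau.
\end{equation}
We have $Z=\int_kZ_k$, with $Z_k=d\Gamma(e^{ikx}z)$ and $z=e^{-(p+k)^2/T}\Pi-e^{-p^2/T}\Pi^{(k)}$. By translation invariance and (\ref{eq:mats}), $\av{Z^*Z}\ge T\int_k\chi_0(Z_k)$. For $k_1^2\le k^2\le\e T$, we apply (\ref{eq:bog}) with $j=k^{-2}(\Pi+\Pi^{(k)})$. In this range $e^{-(p+k)^2/T}\Pi=\Pi+O(\e)$ and $|\cD_k(j)|\le C\e^3/k^2$. Since $\int\Delta_k\Pi^2dn=k^2\int\Pi^2dn$, (\ref{eq:Pi}) and (\ref{eq:ek}) give
\[
\chi_0(Z_k)\ge\frac{2\rho_s-C\tau-e_k}{k^2}.
\]
Integrating over this range, we obtain
\[
\av{Z^*Z}\ge(2\rho_s-C\tau)\frac T{4\pi}\log\frac{\e T}{k_1^2}-CT\frac{k_0}{k_1}\ge2\rho_s\rho_n-C\tau.
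\]
With (\ref{eq:XZ}), we conclude that $\av{X^2}\le\rho_s^2+C\tau$.
\end{proof}

\begin{prop}\label{prop:low}
In (I) and (II), we have $T\int_{|k|\le k_1}\chi_0(k)\ge2\rho_sB-C\e^{17/15}$.
\end{prop}

\begin{proof}
Let $0<|k|\le k_1$ and $j=\Pi-\Pi^{(k)}$. We expand the operators in $\cD_k(j)$, moving all phases to the left with $(e^{ikx}j)^*=-e^{-ikx}(\Pi-\Pi^{(-k)})$.

Every term containing a factor $\Pi^{(\pm k)}$ has seminorm at most $e_k$. To see this, write the other factors as superpositions of translations, with weights whose modulus does not depend on $k$. By Minkowski's inequality, it is then enough to note that, for $h=h_x^{1/k_0^2}$ and all $x,y$, Plancherel's identity gives
\[
\int_k\av{a^*(e^{ik\cdot}h)\,a_y^*a_y\,a(e^{ik\cdot}h)}=\int h(x')^2\rho_2(x'-y)\,dx'\le Ck_0^2.
\]

In the remaining terms, we use $e^{ik(x_1-x_2)}=1+O(\e)$ on the support of $w$. Then $\mathbf j$ and $\mathbf j^*$ reduce to a phase times $\Pi_1+\Pi_2$, while $\mathbf j^*\mathbf j$ and $\mathbf j\mathbf j^*$ reduce to $(\Pi_1-\Pi_2)^2$. With Lemma~\ref{lm:four},
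\[
\cD_k(j)\le\la\big[4\|\Pi_1\|_w^2+2(\Pi_1\Pi_2,1)_w-2(\Pi_1^2,1)_w+C\e+e_k\big]\le\la\big(4\rho_s^2+C\tau+e_k\big).
\]

We now apply (\ref{eq:bog}) with $z=1$ and with the test function $j/(k^2+2\nu)$. Using (\ref{eq:Pi}), (\ref{eq:ek}) and $\nu=\la\rho_s$, we find
\[
\chi_0(k)\ge\frac{2\rho_s-\rho_s^{-1}(C\tau+e_k)}{k^2+2\nu}.
\]
By Cauchy-Schwarz and $\rho_s\ge\e^{2/15}$, the integral of the error over $|k|\le k_1$ is at most
\[
C\rho_s^{-1}\big(\tau|\log\e|+k_0/\sqrt\nu\big)\le C\e^{2/15}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:W}}

In (III), we drop the term with $\chi_0$ in (\ref{eq:high}). With (\ref{eq:B}) and $D_1=\rho_n+O(\be)$,
\[
W\ge2-(1-D_1)^2-C\e^{1/2}\be\ge2-\rho_s^2-C\e^{2/15}\be.
\]
This is the claim, since $2/15>1/8$.

In (I) and (II), Prop.~\ref{prop:high}, (\ref{eq:impr}) and Prop.~\ref{prop:low} give
\[
W\ge1+2\sigma-2\rho_nB-D_1^2-C\e^{17/15}.
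\]
We compare this with $2F'(\la)=1+\rho_n^2+2\rho_s\sigma$. In (I), the quantities $\rho_n,\sigma,B,D_1$ are all $O(\e^{3/4})$, so the two main terms differ by $O(\e^{3/2})$. In (II), (\ref{eq:B}) gives
\[
1+2\sigma-2\rho_nB-D_1^2=2F'(\la)-(\rho_n-D_1)^2+O(\e^2)=2F'(\la)+O(\be^2).
\]
This concludes the proof. \qed

\appendix

\section{Comparison of Potentials with Equal Scattering Length}\label{app:A}

In this appendix we prove Prop.~\ref{prop:ren}. We first compare eigenvalues in a finite box.

\begin{lemma}\label{lm:eig}
There is an absolute constant $\alpha_0$ with the following property. Let $E\ge2$, $1\le N,L\le E$ and $\ell\le E^{-\alpha_0}$. Let $V_1,V_2:\mathbb R^2\to[0,\infty]$ be radial, supported in $|x|\le\ell$, and with the same scattering length. Let $e_j(V_i)$ be the eigenvalues of the $N$-boson Hamiltonians in a square of side $L$, both with Dirichlet or both with Neumann conditions. If $e_j(V_1)\le E$, then $e_j(V_2)\le e_j(V_1)+1$.
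\end{lemma}

\begin{proof}
Let $H$ be the Hamiltonian with potential $V_1$, and let $\psi$ be a normalized vector in the span of its first $j$ eigenfunctions. We construct a trial function for $V_2$ that depends linearly on $\psi$. We set $s=\ell^{1/20}$ and $b=\ell^{1/2}$.

\emph{Step 1: multiple collisions.} We have $\psi=e^{-H/E}\xi$ with $\|\xi\|\le e$. Hence $|\psi|\le e^{\Delta/E}|\xi|$, with $\Delta$ the Neumann Laplacian. It follows that the marginal density of any $m\le4$ particles is bounded by $(CE)^m$.

Call a configuration $s$-bad if some pair has distance at most $s$ and, in addition, either a second pair has distance at most $s$, or some particle is within $s$ of the boundary. The $2s$-bad set has probability at most $E^Cs^3$. Taking a product of elementary cutoffs, we find a smooth symmetric function $0\le\Theta\le1$ that vanishes on the $s$-bad set and equals one outside the $2s$-bad set, with $|\nabla^m\Theta|\le E^Cs^{-m}$ for $m=1,2$. Then $\|\Theta\psi-\psi\|\le E^Cs$, and the energy of $\Theta\psi$ is
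\[
\operatorname{Re}\av{\Theta^2\psi,H\psi}+\||\nabla\Theta|\psi\|^2\le e_j(V_1)+E^Cs.
\]

\emph{Step 2: regularity near one collision.} Fix a pair $P=\{i,i'\}$. Let $z=x_i-x_{i'}$, and let $y$ collect the center of mass of the pair and the other positions. Let $\psi_P$ be $\Theta\psi$ times a smooth radial cutoff in $z$, equal to one for $|z|\le s/2$ and to zero for $|z|\ge s$.

The function $\psi_P$ vanishes near the boundary and near all other collisions. By the product rule it belongs to the domain of $-\Delta+V_1(z)$ on $\mathbb R^{2N}$, and its image has norm at most $E^Cs^{-2}$. This operator is the sum of two commuting non-negative operators, namely $-2\Delta_z+V_1(z)$ and the kinetic energy in $y$. Therefore
\begin{equation}\label{eq:mixed}
\|\psi_P\|_{H^1}+\|\nabla_z\nabla_y\psi_P\|\le E^Cs^{-2}.
\end{equation}

\emph{Step 3: change of potential.} Let $\varphi\in H^1(\mathbb R^2)$ have trace $\sum_mc_me^{im\vartheta}$ on $|z|=b$. We define $\mathcal R\varphi=\varphi$ for $|z|\ge b$, and $\mathcal R\varphi=\sum_mc_m\varphi_m(|z|)e^{im\vartheta}$ for $|z|<b$. Here $\varphi_0$ is the minimizer in (\ref{eq:a}) for $V_2$ and $R=b$, while
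\[
\varphi_m(r)=1_{r>\ell}\,\frac{(r/\ell)^{|m|}-(\ell/r)^{|m|}}{(b/\ell)^{|m|}-(\ell/b)^{|m|}},\qquad m\ne0.
\]
The forms $\int_{|z|<b}(2|\nabla\varphi|^2+V_i|\varphi|^2)$ are diagonal in $m$. For $m=0$ their minima at fixed $c_0$ agree, because the scattering lengths do. For $m\ne0$, the old energy is at least $4\pi|m||c_m|^2$, and the new one is at most $1+C\ell^2/b^2$ times this value. So $\mathcal R$ increases the energy in $z$ by at most a factor $1+C\ell$.

Moreover, $0\le\varphi_m\le1$, and the mean of $|\varphi|^2$ on a circle of radius $r\le1/2$ is at most $C|\log r|\|\varphi\|_{H^1}^2$. Hence
\begin{equation}\label{eq:R}
\|(\mathcal R-1)\varphi\|_2\le Cb^{1/2}\|\varphi\|_{H^1}.
\end{equation}

We set $\tilde\psi=\Theta\psi+\sum_P(\mathcal R-1)\psi_P$, with $\mathcal R$ acting on the relative coordinate of $P$. This function is symmetric. On the support of the term indexed by $P$, all other pair distances and all distances to the boundary exceed $b$. So the boundary condition is preserved, and the changes of energy add up. Since $\mathcal R$ commutes with $\nabla_y$, (\ref{eq:mixed}) and (\ref{eq:R}) show that the kinetic energy in $y$ changes by at most $E^Cb^{1/2}s^{-4}=E^Cs$.

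Altogether, $\|\tilde\psi-\psi\|\le E^Cs$, and the energy of $\tilde\psi$ with potential $V_2$ is at most $e_j(V_1)+E^Cs$. For $\alpha_0$ large, the min-max principle gives the claim.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:ren}]
Let $U=gw$ and $v\in\{V,U\}$. For small $Y$, both potentials have range at most $\ell$. For $\#\in\{{\rm D},{\rm N}\}$, let $H$ be the Fock space Hamiltonian with Dirichlet or Neumann conditions, and let
\[
p_v^\#(\mu,L)=TL^{-2}\log\tr e^{-(H-\mu\cN)/T}\ge0.
\]
Let $p_v(\mu)$ be the limit of the Dirichlet pressures. Since $v\ge0$, the usual bracketing gives
\begin{equation}\label{eq:brack}
\frac{L^2}{(L+1)^2}\,p_v^{\rm D}(\mu,L)\le p_v(\mu)\le p_v^{\rm N}(\mu,L).
\end{equation}

\emph{Stability.} Two particles in a Neumann square of side $r\in[8\ell,1]$ have energy at least $cY/r^2$. Indeed, let $x_2$ lie in the concentric square of side $r/2$. By (\ref{eq:a}), the energy in $x_1$ controls $cY$ times the squared mean of the wave function on the circle $|x_1-x_2|=r/4$. The Poincar\'e inequality in both variables then gives the bound.

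Now divide a box of side $L\ge1$ into cells whose side is a small multiple of $Y^{1/2}$. Grouping the particles in each cell into pairs, we obtain $H\ge12\cN-CL^2/Y$. For $\mu\le2$, it follows that
\[
\tfrac34H-\mu\cN\ge d\Gamma(1-\Delta/2)-CL^2/Y.
\]
Hence $p_v^\#(\mu,L)\le C/Y$.

\emph{Change of potential.} Let $Y^{-10}\le L\le2Y^{-10}$ and $E=Y^{-30}$. By the last inequality, the eigenvalues of $H$ above $E$ contribute at most $e^{-(E/4-CL^2/Y)/T}\le1$ to the partition function. The other eigenvalues belong to sectors with $N\le E$. For $\alpha\ge30\alpha_0$, we can apply Lemma~\ref{lm:eig} in both directions, and we find
\begin{equation}\label{eq:pp}
|p_V^\#(\mu,L)-p_U^\#(\mu,L)|\le2L^{-2}.
\end{equation}

\emph{Change of boundary conditions.} We use a reflection argument, as in \cite{Ro,HHST}. Let $L'=L+2L^{1/2}$, and let $\pi$ fold the concentric square of side $L'$ onto the square of side $L$. Choose a function $\zeta$ vanishing on the boundary of the larger square, with $\sum_{x\in\pi^{-1}(y)}\zeta(x)^2=1$ and $|\nabla\zeta|\le CL^{-1/2}$.

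The map $\psi\mapsto\prod_i\zeta(x_i)\,\psi(\pi x_1,\dots,\pi x_N)$ is an isometry. It increases the kinetic energy by at most $CN/L$. It does not increase the potential energy for $U$, since $\pi$ is a contraction and $U$ is radially non-increasing. Thus
\[
L^2p_U^{\rm N}(\mu-C/L,L)\le L'^2p_U^{\rm D}(\mu,L').
\]
By convexity in $\mu$ and the bound $C/Y$ on the pressures, we obtain, for $\mu\le1$,
\begin{equation}\label{eq:ND}
p_U^{\rm N}(\mu,L)\le p_U^{\rm D}(\mu,L')+CY^{-1}L^{-1/2}.
\end{equation}
In particular, the Neumann pressures for $U$ converge to $p_U$, and by bracketing so do the periodic ones.

\emph{Conclusion.} For $L=Y^{-10}$, the bounds (\ref{eq:brack}), (\ref{eq:pp}) and (\ref{eq:ND}) give $|p_V(\mu)-p_U(\mu)|\le CY^4$ for all $\mu\le1$. We have $p_v(0)\le CT^2$, while a coherent state shows that $p_U(1)\ge1/(2g)$. So, for both potentials, the concave function $\mu-p_v(\mu)$ attains its maximum in $\mu\le1$. These maxima are $f(1,T)$ and $\lim_Lf_L(g)$, and the proposition follows.
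\end{proof}

\section{The Coupling Constant and the Bogoliubov Integrals}\label{app:B}

\begin{proof}[Proof of Lemma \ref{lm:g}]
The scattering length of $gw$ is continuous in $g$. It tends to zero as $g\to0$, and it equals $c\ell>\fa$ for $g=1$. This proves existence.

Let $\phi\ge0$ be the radial solution of $2\Delta\phi=gw\phi$ that equals $\log(|x|/\fa)$ for $|x|\ge\ell$. Then
\[
\phi(x)=-\log\fa+\frac g{4\pi}\int\log|x-y|\,w(y)\phi(y)\,dy,\qquad \frac g{4\pi}\int w\phi=1.
\]
Since $\phi$ is increasing, we have $|\nabla\phi|\le Cg\phi/\ell$. Hence $g\phi/4\pi=1+O(g)$ for $|x|\le\ell$. Integrating the first identity against $w$, we find
\[
8\pi/g=\log(\ell_w^2/\fa^2)+O(g)=\delta^{-1}+\log(\ell_w^2Y)+O(g),
\]
which implies (\ref{eq:g}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:int}]
With the energy as integration variable,
\[
I'(\nu)=\frac1{4\pi}\int_0^\infty\Big(1-\frac\nu{\sqrt{s^2+\nu^2}}\Big)\frac{ds}{e^{s/T}-1}.
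\]
For $\nu\ge T$, this is $O(T)$. For $\nu<T$, we replace the Bose factor by $1_{s<T}\,T/s$. By (\ref{eq:zero}), the error is $O(\nu\log(2+T/\nu))$. The new integral equals
\[
\frac T{4\pi}\log\frac{\nu+\sqrt{\nu^2+T^2}}{2\nu}=D(2\nu)+O(\nu).
\]
This proves (\ref{eq:I}).

Since $0\le1-k^2/E_k\le\min\{1,\nu/k^2\}$, the zero temperature part of $\sigma_r$ is $O(\nu|\log Y|)$. In the thermal part, we replace $\widehat u_r$ and $\hw$ by one. By $1-\widehat u(k)\le Ck^2$, the error is $O(r^2T^2)$. What remains is $I'(\nu)$, and (\ref{eq:sigma}) follows. In the same way, the thermal part of $\Phi$ is $I(\nu)+O(\ell^2)$.

We split the zero temperature part of $\Phi$ at $k^2=1/\ell$. Below this value we replace $\hw$ by one, and above it we expand $E_k$ to second order in $\nu$. Up to $O(\ell)$, the two parts are
\begin{align*}
\frac1{8\pi}\int_0^{1/\ell}\big(\sqrt{s^2+2\nu s}-s-\nu\big)ds&=\frac{\nu^2}{16\pi}\Big(\frac12+\log\frac{\nu\ell}2\Big)+O(\ell),\\
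-\frac{\nu^2}{16\pi^2}\int_{k^2>1/\ell}\frac{\hw(k)^2}{k^2}\,dk&=\frac{\nu^2}{16\pi}\Big(2\gamma+\log\frac{\ell_w^2}{4\ell}\Big)+O(\ell).
\end{align*}
In the second line we used $\hw(k)^2=\iint w(x)w(y)J_0(|k||x-y|)\,dxdy$ and $\int_\eta^\infty J_0(s)\,ds/s=\log(2/\eta)-\gamma+O(\eta^2)$. Adding the two lines gives (\ref{eq:Phi}).
\end{proof}

\end{document}
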